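\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\BO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tow}{tow}

\title{Tight Bounds for Distributed Coloring of High-Degree Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Randomized distributed algorithms color $n$-node graphs of maximum degree
$\Delta$ with $\Delta+1$ colors in $\BO(\log^* n)$ rounds once $\Delta$ is at
least polylogarithmic in $n$. At such degrees, the known randomized lower bounds
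are constant, which left open whether $\BO(1)$ rounds suffice. We show that they
do not. For every constant $C>1$ and all $\Delta$ between $\log^2 n$ and
$n^{1/\log^* n}$, the randomized complexity of $C\Delta$-coloring in the LOCAL
model is
\[
\log^* n-\log^*\log^* n\pm\BO(1).
\]
The lower bound holds on trees and for success probability $1/2$. It implies
that the known $\BO(\log^* n)$-round algorithms for $(\Delta+1)$-coloring and
$\Delta$-coloring graphs of high degree are optimal. We also show that, for
every fixed $r$ and the same range of degrees, the smallest number of colors
attainable in $r$ rounds is $\Delta\cdot(\log^{(r)}n)^{\Theta(1)}$.
\end{abstract}

\section{Introduction}

Neighbors in a network often must avoid using the same resource, be it a
frequency, a time slot, or a lock. Coloring is the standard abstraction of this
task, and the number of communication rounds it takes measures how far a node
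has to look in order to break symmetry with its neighbors.

With randomization, large degrees make the task easier. If the maximum degree
$\Delta$ is at least polylogarithmic in the number of nodes $n$, every
neighborhood behaves almost as expected. Nodes try random colors, and the fewer
of them remain uncolored, the more colors each may try at once. The uncolored
fraction then drops like the inverse of a tower of exponentials. This technique,
due to Schneider and Wattenhofer~\cite{SW}, underlies a family of
$\BO(\log^* n)$-round algorithms that by now covers $\Delta+1$ colors and even
fewer.

It is tempting to call these algorithms optimal, as coloring a ring takes
$\Omega(\log^* n)$ rounds~\cite{Linial,Naor}. However, that bound relies on a
small palette: with $\log n$ colors, a ring can be colored in constant time. The
recent randomized lower bound of Balliu et al.~\cite{BBD} is likewise constant
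for $\Delta\geq\log n$. To our knowledge, no previous result excluded a
constant-time randomized algorithm for $(\Delta+1)$-coloring all graphs of high
degree.

We exclude it, and for palettes of size $C\Delta$ with constant $C>1$ we
determine the complexity up to an additive constant. If
$\log^2 n\leq\Delta\leq n^{1/\log^* n}$, then
$\log^* n-\log^*\log^* n\pm\BO(1)$ rounds are necessary and sufficient
(Corollary~\ref{coro:tight}). This is about twice the time needed on the ring.
As a consequence, $(\Delta+1)$-coloring of high-degree graphs takes
$\Theta(\log^* n)$ rounds. Our proof also covers algorithms with a fixed running
time. In $r$ rounds the optimal number of colors is
$\Delta\cdot(\log^{(r)}n)^{\Theta(1)}$, so every additional round reduces the
overhead exponentially (Corollary~\ref{coro:tradeoff}).

The main contribution is the lower bound. We remove the rounds of an algorithm
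one at a time, at the price of a single exponential in the error per round. The
difficulty is to keep this price almost independent of $\Delta$; even a factor
of $\log\Delta$ in the exponent would be fatal. To this end, each node simulates
the missing round under a perturbed distribution, which we obtain from a
fixed-point theorem. The perturbation is strong enough to expose the conflicts
the node must prepare for, yet its cost does not depend on the degree.

For $\Delta>n^{1/\log^* n}$ our lower bound is of order $\log_\Delta n$. This is
tight on trees. On general graphs, we leave the gap to $\BO(\log^* n)$ open in
that range.

\section{Related Work}

Schneider and Wattenhofer~\cite{SW} showed that, for at least polylogarithmic
degrees, $\BO(\Delta)$ colors can be achieved in $\BO(\log^* n)$ rounds and
$\BO(\Delta\log^{(r)}n)$ colors in constant time for every fixed $r$. Elkin,
Pettie, and Su~\cite{EPS} obtained the former running time for
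$(1+\delta)\Delta$ colors. Following Chang, Li, and Pettie~\cite{CLP},
Halld\'orsson, Nolin, and Tonoyan~\cite{HNT} gave an $\BO(\log^* n)$-round
$(\Delta+1)$-coloring algorithm for $\Delta\geq\log^{2+\Omega(1)}n$ that uses
messages of $\BO(\log n)$ bits. For larger polylogarithmic degrees, the same
running time is known for $\Delta$ colors~\cite{FHM} and for about
$\Delta-\sqrt{\Delta}$ colors~\cite{FHJM}, provided that such a coloring exists.
Table~\ref{table} gives an overview.

\begin{table}[t]
\caption{Randomized coloring in the LOCAL model. The upper half lists
algorithms, the lower half lists lower bounds.}\label{table}
\begin{center}\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}\hline
reference & colors & degree & rounds\\ \hline\hline
\cite{SW} & $\BO(\Delta)$ & $\Delta\geq\log^{1+\Omega(1)}n$ & $\BO(\log^* n)$\\
\cite{HNT} & $\Delta+1$ & $\Delta\geq\log^{2+\Omega(1)}n$ & $\BO(\log^* n)$\\
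Theorem~\ref{thm:upper} & $(1+\delta)\Delta$ & $\Delta\geq\log^2 n$ &
$\log^* n-\log^*\log^* n+\BO(1)$\\ \hline
\cite{Linial,Naor} & $\BO(1)$ & $\Delta=2$ & $\Omega(\log^* n)$\\
\cite{BBD} & $\BO(\Delta)$ & any &
$\Omega(\min\{\log\Delta/\log\log\Delta,\ \log_\Delta\log n\})$\\
Theorem~\ref{thm:lower} & $\BO(\Delta)$ & $\Delta\geq\log n$ &
$\min\{\log^* n-\log^*\log^* n,\ \log_\Delta n\}-\BO(1)$\\ \hline
\end{tabular}
\end{center}
\end{table}

Apart from the bounds for the ring, lower bounds for more than $\Delta$ colors
were long confined to one or two rounds~\cite{KW,Kashyap} or to weaker
models~\cite{HKMS}. The closest work to ours is by Balliu et al.~\cite{BBD}. They
prove that $\BO(\Delta)$-coloring takes
$\Omega(\min\{\log\Delta/\log\log\Delta,\log_\Delta n\})$ rounds
deterministically. For randomized algorithms, $\log_\Delta n$ is replaced by
$\log_\Delta\log n$. Their bound exceeds $\log^* n$ for suitable small degrees,
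whereas ours addresses the degrees at which it is trivial.

Both proofs are forms of round elimination~\cite{Linial,BFH,Brandt}. The generic
randomized version of this technique raises the error probability to a power of
about $1/\Delta$ in each step. For $\Delta\geq\log n$, it therefore turns a
polynomially small error into a constant at once. Khoury and Schild~\cite{KS}
avoid such losses for matching by means of a self-reduction. Relaxing a color to
a set of colors with a few exceptional edges is an idea of Balliu, Brandt, Kuhn,
and Olivetti~\cite{BBKO}. It also appears in~\cite{BBD}, where, as in our proof,
the faster algorithms may fail on some of the nodes. Our relaxation bounds the
sizes of the intersections of the sets, similarly to the algorithm of Maus and
Tonoyan~\cite{MT}. We further need that sparse node sets computed in few rounds
are small. For independent sets and arbitrary radius, Rahman and
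Vir\'ag~\cite{RV} bound the density by $(1+o(1))\ln\Delta/\Delta$. We require a
much smaller numerator and prove a suitable bound in Lemma~\ref{lemma:density}.

Lenzen and Wattenhofer~\cite{LW} prove a lower bound of $(1-o(1))\log^* n$
rounds for symmetric balls-into-bins algorithms that send $\BO(n)$ messages. We
use their way of accounting for the tower: if resources are linear, few parties
can have many options, and a bounded number of options can be defeated at a cost
of one exponential in probability. In their model the scarce resource is
messages. In ours communication is free, and scarcity has to be derived from the
size of the palette. They also group bins into buckets to skip the first levels
of the tower, as our algorithm does with colors.

Section~\ref{sec:prelim} collects standard tools. Section~\ref{sec:upper} states
the model and the upper bounds. Section~\ref{sec:lower} proves the lower bound
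and derives the tight results.

\section{Preliminary Statements}\label{sec:prelim}

We write $\log$ for the binary logarithm, $\log^{(r)}$ for its $r$-fold iterate,
and $\log^* x:=\min\{r\geq 0\,|\,\log^{(r)}x\leq 1\}$. Conversely,
$\tow_0(x):=x$ and $\tow_{r+1}(x):=2^{\tow_r(x)}$. Moreover,
$[N]:=\{1,\ldots,N\}$ and $x_+:=\max\{x,0\}$. An event occurs \emph{with high
probability (w.h.p.)} if its probability is $1-\BO(n^{-\gamma})$, where the
constant $\gamma>0$ can be prescribed.

\begin{theorem}[Chernoff's Bound]\label{thm:chernoff}
Let $X_1,\ldots,X_N$ be Bernoulli variables, each of which equals $1$ with
probability at most $p$ given any outcome of its predecessors. Then
$\Pr[\sum_j X_j\geq s]\leq 2^{-s}$ for all $s\geq 6pN$.
\end{theorem}

\begin{theorem}[McDiarmid's Inequality]\label{thm:mcdiarmid}
Let $X$ be a function of $N$ independent variables, each of which affects $X$ by
at most $1$. Then $\Pr[X\geq\E X+s]\leq e^{-2s^2/N}$ for all $s\geq 0$.
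\end{theorem}

Our algorithm calls the following deterministic routine.

\begin{theorem}[Barenboim and Elkin~\cite{BE}]\label{thm:be}
Graphs of maximum degree less than $b$, with identifiers of size polynomial in
$n$, can be colored with $b$ colors in $\frac12\log^* n+\BO(b)$ rounds.
\end{theorem}

The lower bound uses a classical consequence of Brouwer's fixed-point theorem.

\begin{lemma}[Hartman and Stampacchia~\cite{HS}]\label{lemma:fixed}
Let $\cN\subset\mathbb{R}^N$ be non-empty, compact, and convex, and let
$F:\cN\to\mathbb{R}^N$ be continuous. Then some $\nu\in\cN$ satisfies
$\langle\nu',F(\nu)\rangle\leq\langle\nu,F(\nu)\rangle$ for all $\nu'\in\cN$.
\end{lemma}
\begin{proof}
Map $\nu$ to the point of $\cN$ closest to $\nu+F(\nu)$. This map is continuous
and thus has a fixed point $\nu$. Being the closest point of a convex set means
that $\langle\nu'-\nu,F(\nu)\rangle\leq 0$ for all $\nu'\in\cN$.
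\end{proof}

\section{Coloring Algorithms}\label{sec:upper}

\subsection{Model}

We work in the LOCAL model. The $n$ nodes of a graph have distinct identifiers
from $[n^3]$ and private random bits. Each node knows $n$, a bound $\Delta$ on
the maximum degree, and its own degree, and it addresses its edges by port
numbers. In each synchronous round, it may send an arbitrary message to each
neighbor. Local computation is unrestricted.

\begin{problem}[$q$-Coloring]
Each node must output a color from $[q]$, such that adjacent nodes output
different colors. We write $q=C\Delta$.
\end{problem}

In this section, $n$ is sufficiently large and
$\ell:=\lceil(\gamma+2)\log n\rceil$.

\subsection{Basic Algorithm}

We first restate the algorithm of Schneider and Wattenhofer~\cite{SW}, because
we need its exact number of rounds. Ties are broken by identifiers as
in~\cite{BEPS}. Suppose that degrees are at most $D\geq\ell$ and that
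$R\geq 32D$ colors are available. Set
\[
D_1:=D,\qquad k_j:=\lfloor R/(4D_j)\rfloor,\qquad
D_{j+1}:=\max\{6\cdot 2^{-k_j}D_j,\ \ell\}.
\]
In round $j$, Algorithm $\A_1(R,D)$ proceeds as follows.
\begin{enumerate}
\item Each uncolored node draws $k_j$ colors uniformly and independently and
sends them to its neighbors. Each colored node sends its color.
\item If possible, an uncolored node adopts a drawn color that is neither the
color of a neighbor nor was drawn by a neighbor of smaller identifier.
\end{enumerate}
Clearly, adjacent nodes never adopt the same color.

\begin{lemma}\label{lemma:basic}
We have $k_j\geq\min\{\tow_{j-1}(k_1),\lfloor R/(4\ell)\rfloor\}$. If
$k_1+\ldots+k_r\geq\ell$, then w.h.p.\ all nodes are colored after $r$ rounds. In
particular, for $R\in\Omega(\log^2 n)$ the algorithm takes
$(\log^* n-\log^* k_1)_++\BO(1)$ rounds w.h.p.
\end{lemma}
\begin{proof}
The sequence $D_j$ is non-increasing, so $k_j\geq 8$ and
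$k_{j+1}\geq\min\{2^{k_j},\lfloor R/(4\ell)\rfloor\}$. This gives the first
claim.

Suppose that each node has at most $D_j$ uncolored neighbors when round $j$
starts. Reveal the draws in order of increasing identifiers. When it is a node's
turn, at most $D+k_jD_j\leq R/2$ colors are forbidden to it. It therefore stays
uncolored with conditional probability at most $2^{-k_j}$. By
Theorem~\ref{thm:chernoff}, each node is left with at most $D_{j+1}$ uncolored
neighbors, except with probability $2^{-\ell}$. We may assume $r\leq\ell$, and a
union bound over nodes and rounds gives the second claim. For the last one, note
that $k_j\in\Omega(\log n)$ after $(\log^* n-\log^* k_1)_++\BO(1)$ rounds.
\end{proof}

\begin{corollary}\label{coro:constant}
For fixed $r\geq 1$ and $\Delta\geq\log^2 n$, a coloring with
$\BO(\Delta\log^{(r)}n)$ colors can be computed in $r$ rounds w.h.p.
\end{corollary}
\begin{proof}
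Take $D:=\Delta$ and $R:=4\Delta\lceil(\gamma+3)\log^{(r)}n\rceil$. Then
$k_r\geq\ell$.
\end{proof}

\subsection{Variations}

The routine of Theorem~\ref{thm:be} needs only half as many rounds as $\A_1$. We
can thus afford to run it on subgraphs of slowly growing degree, which leaves
fewer nodes for $\A_1$. Let $q\geq(1+\delta)\Delta$ for a constant
$\delta\in(0,1]$, and set
\[
b:=\big\lceil\sqrt{\log^* n}\,\big\rceil,\qquad
m:=\lceil(1+\delta/2)\Delta/b\rceil,\qquad p:=36/(\delta^2b).
\]
Split the palette into $m$ buckets of $b$ colors and a reserve of
$R\geq\delta\Delta/4$ colors. Algorithm $\A_2$ has the following steps, the last
two of which run concurrently.
\begin{enumerate}
\item Each node picks a bucket uniformly at random and announces it. A node is
\emph{crowded} if at least $b$ neighbors picked the same bucket. Nodes announce
whether they are crowded.
\item For each bucket, the nodes that picked it and are not crowded color
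themselves with its colors, using Theorem~\ref{thm:be}.
\item The crowded nodes run $\A_1(R,24p\Delta)$ on the reserve.
\end{enumerate}

\begin{lemma}\label{lemma:crowded}
If $\Delta\geq\log^2 n$, then w.h.p.\ each node has at most $24p\Delta$ crowded
neighbors.
\end{lemma}
\begin{proof}
Let $N^-(u)$ and $N^+(u)$ be the neighbors of $u$ with smaller and larger
identifiers. Call a bucket \emph{overloaded in} $N^\pm(u)$ if at least
$|N^\pm(u)|/m+\delta b/6$ nodes of this set pick it. As
$\Delta/m\leq(1-\delta/3)b$, the bucket of a crowded node $u$ is overloaded in
$N^-(u)$ or in $N^+(u)$.

By Chebyshev's inequality, a given bucket is overloaded in $N^-(u)$ with
probability at most $p$. By Theorem~\ref{thm:mcdiarmid}, more than $2pm$ buckets
are overloaded with probability $e^{-\Omega(\Delta/b^4)}=n^{-\omega(1)}$. Now
reveal the choices in order of increasing identifiers. The event that at most
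$2pm$ buckets are overloaded in $N^-(u)$ and $u$ picks one of them has
conditional probability at most $2p$. By Theorem~\ref{thm:chernoff}, w.h.p.\ it
occurs for at most $12p\Delta$ neighbors of any node. The reverse order handles
$N^+(u)$.
\end{proof}

\begin{theorem}\label{thm:upper}
Let $\delta>0$ be a constant, $1+\delta\leq C\leq\log n$, and
$\Delta\geq\log^2 n$. A $C\Delta$-coloring can be computed in
$\log^* n-\log^*(C+\log^* n)+\BO(1)$ rounds w.h.p.
\end{theorem}
\begin{proof}
If $C\geq\log^* n$, run $\A_1(C\Delta,\Delta)$ and apply
Lemma~\ref{lemma:basic}. Otherwise assume $\delta\leq 1$ and run $\A_2$. Step~2
takes $\frac12\log^* n+\BO(\sqrt{\log^* n})$ rounds. By
Lemma~\ref{lemma:crowded}, Lemma~\ref{lemma:basic} applies to Step~3 with
$k_1\in\Omega(b)$. Hence this step takes $\log^* n-\log^*\log^* n+\BO(1)$ rounds.
\end{proof}

Trees of very large degree can be colored faster, by the peeling procedure
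of~\cite{BEforest}.

\begin{lemma}\label{lemma:trees}
For $\Delta\geq\log^3 n$, trees can be colored with $\Delta$ colors in
$\BO(\log_\Delta n)$ rounds w.h.p.
\end{lemma}
\begin{proof}
Repeatedly remove all nodes with at most $\sqrt\Delta$ remaining neighbors. At
most a $2/\sqrt\Delta$ fraction survives each iteration. Direct each edge away
from the endpoint removed first, breaking ties by identifiers. Now each node
draws $\ell$ colors and adopts one that no out-neighbor drew. As
$\ell\sqrt\Delta\leq\Delta/2$, it fails with probability at most $2^{-\ell}$.
\end{proof}

\section{Lower Bound}\label{sec:lower}

We bound the probability of a conflict on the infinite regular tree and then
transfer the result to finite trees.

\subsection{Definitions}

Consider the infinite $\Delta$-regular tree, $\Delta\geq 2$, with a port
numbering in which each edge has the same port $i\in[\Delta]$ at both ends. Its
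nodes carry independent, identically distributed labels from a finite set, each
element of which has positive probability. The \emph{$t$-view} of a node consists
of the labels within distance $t$, indexed by the sequences of ports leading to
them. We fix a node $v$ and denote its neighbor at port $i$ by $v_i$. For a
function $f$ of $t$-views, $f(u)$ is its value on the view of node $u$.

\begin{definition}[Coloring Rules]
A \emph{coloring rule} of radius $r$ maps $r$-views to colors. Its \emph{error}
is the expected number of neighbors of $v$ that get the same color as $v$.
\end{definition}

For $t\geq 1$ we split a $t$-view as $(X,Y_1,\ldots,Y_\Delta)$. Here $X$ is the
$(t-1)$-view, and $Y_i$ consists of the labels at distance exactly $t$ behind
port $i$. These parts are independent. Let $P_i$ be the law of $Y_i$ and let
$P:=\prod_iP_i$. An index $-i$ means that coordinate $i$ is omitted. Let $W_i$
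be the pair of $(t-1)$-views of $v$ and $v_i$. Three properties are immediate
from the tree structure.
\begin{itemize}
\item[(T1)] $W_i$ determines $(X,Y_i)$ at both $v$ and $v_i$.
\item[(T2)] Given $W_i$, the remaining parts $Y_{-i}(v)$ and $Y_{-i}(v_i)$ are
independent, and each has law $P_{-i}$.
\item[(T3)] The joint law of the views of $v$ and $v_i$ is invariant under
exchanging them.
\end{itemize}

A node that knows only $X$ will simulate the missing labels under a modified
distribution.

\begin{definition}[Tilts]
A \emph{tilt} assigns to each value of $X$ a product distribution
$\pi=\prod_i\pi_i$ for $(Y_1,\ldots,Y_\Delta)$ such that $\pi_i\geq P_i/2$ for
all $i$.
\end{definition}

For a function $f$ of $t$-views, $\E_\pi f$ is thus a function of $X$, and
$\E_\pi[f\,|\,Y_i]$ is a function of $(X,Y_i)$. By (T1), the values of the latter
at $v$ and $v_i$ are determined by $W_i$. Without a subscript, $\E$ and $\Pr$
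always refer to the true distribution of the labels.

Next we define the problem that survives the removal of a round. Nodes output
lists of colors, and each node has a budget for intersections with the lists of
its neighbors. For a list of size $k$, this budget is polynomially smaller than
$k^2$. We call the numbers $1,2,4,\ldots$ \emph{scales}; from now on, $k$ and $b$
always denote scales. Fix a parameter $\eta\in(0,1/24]$ and set
\[
H:=\sum_kk^{-\eta}=\frac{1}{1-2^{-\eta}},\qquad\mbox{so that}\qquad
24\leq 1/\eta\leq H\leq 2/\eta.
\]

\begin{definition}[List Schemes]
Let $\alpha\in(0,1]$ and $B\geq 1$. An \emph{$(\alpha,B)$-scheme} of radius $t$
has pairwise disjoint palettes $Q_k$ with $|Q_k|\leq Bk^\eta\Delta$, finitely
many of which are non-empty. It maps each $t$-view to a list $L$ and
non-negative integer \emph{allowances} $s_1,\ldots,s_\Delta$. Either
$L=\emptyset$, or there is a scale $k$ with
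\[
L\subseteq Q_k,\qquad |L|=k,\qquad \sum_is_i\leq Bk^{2-\alpha}.
\]
The edge $vv_i$ is \emph{violated} if $|L(v)\cap L(v_i)|>s_i(v)+s_i(v_i)$. The
\emph{error} of the scheme is
$\Pr[L(v)=\emptyset]+\sum_i\Pr[vv_i\mbox{ is violated}]$.
\end{definition}

A coloring rule with $C\Delta$ colors, $C\geq 1$, is a $(1,C)$-scheme of the
same error, with singleton lists and zero allowances.

\subsection{Proof}

The proof has three parts. First, we show that a node set computed in few rounds
spans many edges unless its density is close to $1/\Delta$ or smaller. Second, we
use this to reduce the radius of a scheme by one. Third, we show that schemes of
radius zero have large error.

We start with a fact about product spaces: few coordinates can halve the
conditional probability of an event. This remains true if each outcome may
disregard up to $D$ coordinates.

\begin{lemma}\label{lemma:ports}
Let $(Y_1,\ldots,Y_\Delta)$ have product law $\pi$. Let $f,f_1,\ldots,f_\Delta$
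be functions of these variables, and let $D\geq 0$, such that
\begin{equation}\label{eq:defect}
0\leq f_i\leq f\leq 1\qquad\mbox{and}\qquad\sum_i(f-f_i)\leq Df.
\end{equation}
If $w:=\E_\pi f>0$, then
$\sum_i\pi_i\big(\E_\pi[f_i\,|\,Y_i]<w/2\big)\leq 7(D+\ln(1/w))$.
\end{lemma}
\begin{proof}
Let $I_i$ indicate that $\E_\pi[f_i\,|\,Y_i]<w/2$. Set $N:=\sum_iI_i$ and
$m:=\E_\pi N$. Then
\[
\E_\pi[fN]\leq\sum_i\E_\pi[f_iI_i]+Dw\leq(m/2+D)w.
\]
Jensen's inequality for the probability measure $f\pi/w$ and the independence of
the $I_i$ yield
\[
w\,2^{-(m/2+D)}\leq\E_\pi[f2^{-N}]\leq\E_\pi[2^{-N}]\leq e^{-m/2}.
\]
Hence $m(1-\ln 2)/2\leq D\ln 2+\ln(1/w)$, and $2/(1-\ln 2)<7$.
\end{proof}

Set $\lambda:=\log^*\Delta$ and $g_t:=(16\lambda)^{2t}$. The next lemma is the
only place where a loss depends on the degree.

\begin{lemma}\label{lemma:density}\
\begin{itemize}
\item[(i)] Let $t\geq 0$, and let $f$ map $t$-views to $[0,1]$, with $\mu:=\E f$.
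Then
\[
\sum_i\E[f(v)f(v_i)]\geq\Delta\mu^2/g_t-\mu.
\]
\item[(ii)] Let $t\geq 1$, let $\pi$ be a tilt, and let $f,f_1,\ldots,f_\Delta$
be functions of $t$-views satisfying~\eqref{eq:defect}. Suppose that
$w:=\E_\pi f$ never exceeds $\theta\in(0,1]$. With $\mu:=\E w$ and
$a_i:=\E_\pi[f_i\,|\,Y_i]$, we have
\[
\sum_i\E[a_i(v)a_i(v_i)]\geq\Delta\mu^2/g_t-(D+1)\sqrt\theta\,\mu.
\]
\end{itemize}
\end{lemma}
\begin{proof}
For $t=0$, the sum in (i) equals $\Delta\mu^2$. For $t\geq 1$, (i) is the special
case $\pi=P$, $f_i=f$, $D=0$, $\theta=1$ of (ii), by (T1) and (T2). It thus
suffices to derive (ii) for $t$ from (i) for $t-1$.

Write $\tau:=(D+1)\sqrt\theta$. We may assume that $\Delta\mu/g_t>\tau$, as
otherwise the claim is trivial. Define $z_0:=\theta^{-1/2}$, $z_{j+1}:=e^{z_j}$,
and $\theta_j:=z_j^{-2}$. Since $z_\lambda\geq\max\{z_0,\Delta\}$, we have
$\theta_\lambda\leq\sqrt\theta/\Delta\leq\mu/2$. Hence there is a $j<\lambda$ for
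which
\[
h:=w\cdot\one[\theta_{j+1}<w\leq\theta_j]\qquad\mbox{has mean}\qquad
\mu'\geq\mu/(2\lambda).
\]
Applying (i) to the function $h/\theta_j$ of $(t-1)$-views gives
\[
\sum_i\E[h(v)h(v_i)]\geq\Delta\mu'^2/g_{t-1}-\theta_j\mu'.
\]
Let $I_i$ indicate that $a_i<w/2$. Then
\[
a_i(v)a_i(v_i)\geq\tfrac14\,h(v)h(v_i)\big(1-I_i(v)-I_i(v_i)\big).
\]
Fix a value of $X(v)$ with $h(v)>0$. Since $\ln(1/w)\leq 2z_j$ and
$P_i\leq 2\pi_i$, Lemma~\ref{lemma:ports} bounds the conditional expectation of
$\sum_iI_i(v)$ by $14(D+2z_j)$. Using $h(v_i)\leq\theta_j$ and
$\theta_jz_j\leq\sqrt\theta$, we get
\[
\sum_i\E[h(v)h(v_i)I_i(v)]\leq 14\,\theta_j(D+2z_j)\mu'\leq 28\tau\mu'.
\]
By (T3), the same bound holds with $I_i(v_i)$. Finally, $\theta_j\leq\tau$ and
$\Delta\mu'/g_{t-1}\geq 128\lambda\Delta\mu/g_t$, so
\[
\sum_i\E[a_i(v)a_i(v_i)]\geq\frac{\mu'}{4}
\left(\frac{\Delta\mu'}{g_{t-1}}-57\tau\right)
\geq\frac{\mu}{8\lambda}\cdot\frac{64\lambda\Delta\mu}{g_t}
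\geq\frac{\Delta\mu^2}{g_t}.\qedhere
\]
\end{proof}

We can now remove a round. The new list of a node consists of colors that its
old list is likely to contain under a tilt. For any tilt, the intersections of
the new lists can be charged to the nodes so that each is charged little in
expectation. This is not enough, since allowances must be fixed without knowing
the missing labels. We therefore pick a tilt that is a worst case for the charges
it induces itself. For this tilt, the bound in expectation turns into fixed
allowances. Lemma~\ref{lemma:density} then shows that few nodes would need a long
list.

\begin{lemma}\label{lemma:eliminate}
Let $t\geq 1$, $\alpha\geq 24\eta$, and $K\geq(30BHg_t)^{8/\alpha}$. If there is
an $(\alpha,B)$-scheme of radius $t$ and error $\eps\leq 2^{-K^{38}}$, then there
is an $(\alpha/4,H^{10}B)$-scheme of radius $t-1$ and error at most
$K^{-\alpha/8}$.
\end{lemma}
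\begin{proof}
Set $A:=16H^2$, $B':=H^{10}B$, $\Lambda:=K^{18}$, and
$\Gamma:=4e^{\Lambda(\Lambda+1)}$. The assumptions imply
\begin{equation}\label{eq:sizes}
48A^2\leq K,\qquad B'\leq K^3,\qquad \Gamma^2\eps\leq K^{-23}.
\end{equation}
In Steps~1 to~3, a value of $X$ is fixed.

\medskip\noindent\emph{Step 1: Perturbations.}
Let $\cN$ be the set of families $\nu=(\nu_1,\ldots,\nu_\Delta)$, where $\nu_i$
is a measure on the range of $Y_i$ with total mass $|\nu_i|$, such that
\begin{equation}\label{eq:perturb}
0\leq\nu_i\leq\Lambda P_i,\qquad|\nu_i|\leq 1/2,\qquad\sum_i|\nu_i|\leq\Lambda.
\end{equation}
This is a non-empty, compact, convex subset of a Euclidean space. Given
$\nu\in\cN$, define
\[
\pi_i:=(1-|\nu_i|)P_i+\nu_i,\qquad
\rho(y):=\prod_i\left(1+\frac{\nu_i(y_i)}{P_i(y_i)}\right),\qquad
\varphi(y):=\min\{1,\Gamma/\rho(y)\}.
\]
Note that $P_i/2\leq\pi_i\leq P_i+\nu_i\leq(1+\Lambda)P_i$. Consequently,
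$\E_\pi\rho\leq\prod_i(1+(1+\Lambda)|\nu_i|)\leq\Gamma/4$. Markov's inequality
and the definition of $\varphi$ give
\begin{equation}\label{eq:damp}
\E_\pi\varphi\geq 3/4,\qquad\varphi(y)\pi(y)\leq\Gamma P(y),\qquad
\varphi(y)\pi_{-i}(y_{-i})\leq\Gamma P_{-i}(y_{-i}).
\end{equation}
For each scale $k$ and color $c\in Q_k$, set
\[
p_k:=\E_\pi\big[\varphi\,\one[|L|=k]\big],\qquad
w_c:=\E_\pi\big[\varphi\,\one[c\in L]\big].
\]
Thus $w_c\leq p_k\leq 1$ and $\sum_{c\in Q_k}w_c=kp_k$.

We treat a scale $k$ in one of two modes. In the \emph{strict} mode,
$J_i:=\one[|L|=k,\ s_i=0]$. In the \emph{lenient} mode, $J_i:=\one[|L|=k]$. In
either mode, define for $c\in Q_k$
\[
a_{c,i}:=\E_\pi\big[\varphi J_i\one[c\in L]\,\big|\,Y_i\big],\qquad
\sigma_i:=\E_\pi[J_is_i\,|\,Y_i].
\]
The functions $f=\varphi\one[c\in L]$ and $f_i=fJ_i$ satisfy~\eqref{eq:defect},
with $D=Bk^{2-\alpha}$ in the strict mode and $D=0$ in the lenient mode. In the
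strict mode $\sigma_i=0$, and in the lenient mode
$\sum_i\E_\pi\sigma_i\leq Bk^{2-\alpha}$.

\medskip\noindent\emph{Step 2: Charges.}
A \emph{type} is a pair of scales $(k,b)$ with $k\leq K$ and
$k/2\leq b\leq K^7$. They stand for the sizes of the old and the new list. The
type uses the strict mode if $k^2\leq b$, and the lenient mode otherwise. Its
\emph{threshold} and its \emph{charges} are
\[
\theta:=\frac{k}{Ab^{1+2\eta}},\qquad
\kappa_i:=\frac8\theta\sum_{c\in Q_k}
\left(\frac{w_c}{2}-\frac\theta8-a_{c,i}\right)_++\frac{16}{\theta^2}\,\sigma_i.
\]
Each $\kappa_i$ is a non-negative function of $Y_i$ that depends continuously on
$\nu$. We claim that
\begin{equation}\label{eq:charge}
\sum_i\E_\pi\kappa_i\leq U_b:=44A^2B\,b^{2+4\eta-\alpha/2}.
\end{equation}
Color $c$ contributes to $\kappa_i$ only if $w_c>\theta/4$ and $a_{c,i}<w_c/2$,
and it contributes at most $4w_c/\theta$. In both modes,
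$D\leq Bb^{1-\alpha/2}$. Moreover,
$\ln(4/\theta)\leq\ln(4A)+2\ln b\leq(A/2+2)\sqrt b$, so
$D+\ln(4/\theta)\leq ABb^{1-\alpha/2}$. By Lemma~\ref{lemma:ports}, all colors
together contribute at most
\[
28\,\frac k\theta\,\big(D+\ln(4/\theta)\big)\leq 28A^2B\,b^{2+2\eta-\alpha/2}
\]
to the sum in~\eqref{eq:charge}. The terms $\sigma_i$ vanish unless $k>\sqrt b$.
In that case they contribute at most
$16\theta^{-2}Bk^{2-\alpha}\leq 16A^2Bb^{2+4\eta-\alpha/2}$. This
proves~\eqref{eq:charge}.

\medskip\noindent\emph{Step 3: The tilt and the allowances.}
Combine the charges of all types into
\[
F_i:=\sum_{(k,b)}\frac{\kappa_i^{(k,b)}}{(kb)^\eta U_b}.
\]
The map $\nu\mapsto(F_1,\ldots,F_\Delta)$ is continuous. From now on, $\nu$ is the
point provided for this map by Lemma~\ref{lemma:fixed}, and all quantities above
refer to it. Since $\nu_i\leq\pi_i$, \eqref{eq:charge} shows that every
$\nu'\in\cN$ satisfies
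\[
\sum_i\langle\nu'_i,F_i\rangle\leq\sum_i\langle\nu_i,F_i\rangle
\leq\sum_i\E_\pi F_i\leq H^2.
\]
Fix a type, and let $\hat\kappa_i:=\lfloor 3\kappa_i\rfloor$ and
$\beta:=B'b^{2-\alpha/4}$. By~\eqref{eq:sizes}, $\beta\leq K^{17}$. Using
$(kb)^\eta\leq 2b^{2\eta}$, $6\eta\leq\alpha/4$, and $H\geq 24$, we obtain
\begin{equation}\label{eq:worst}
\sum_i\langle\nu'_i,\hat\kappa_i\rangle\leq 3H^2(kb)^\eta U_b
\leq 67584\,H^6B\,b^{2-\alpha/4}\leq\beta/2\qquad\mbox{for all }\nu'\in\cN.
\end{equation}
Suppose that a family $\nu'$ meets the first two conditions
of~\eqref{eq:perturb}, and that each $\nu'_i$ is supported on
$\{\hat\kappa_i\geq 1\}$. Then $\nu'$ also meets the third condition. Otherwise,
scaling it down to total mass $\Lambda>\beta/2$ would
contradict~\eqref{eq:worst}.

Let $s'_i$ be the largest integer $s\geq 0$ with
$P_i(\hat\kappa_i\geq s)\geq 1/(2\Lambda)$. We apply~\eqref{eq:worst} to two such
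families. In the first, $\nu'_i:=\frac12P_i(\,\cdot\,|\,\hat\kappa_i\geq s'_i)$
if $s'_i\geq 1$, and $\nu'_i:=0$ otherwise. In the second, $\nu'_i$ is the
restriction of $\Lambda P_i$ to $\{\hat\kappa_i>s'_i\}$. By the choice of $s'_i$,
both meet the first two conditions of~\eqref{eq:perturb}. They yield,
respectively,
\begin{equation}\label{eq:allow}
\sum_is'_i\leq\beta\qquad\mbox{and}\qquad
\sum_iP_i(\hat\kappa_i>s'_i)\leq\frac{\beta}{2\Lambda}\leq\frac1{2K}.
\end{equation}

\medskip\noindent\emph{Step 4: The new scheme.}
Carrying out Steps~1 to~3 for each value of $X$ defines a tilt. Call a type
$(k,b)$ \emph{available} at $X$ if at least $b$ colors $c\in Q_k$ have
$w_c\geq\theta$. If no type is available, the new list $L'$ is empty. Otherwise,
choose an available type and a set $S$ of $b$ such colors, as a function of $X$.
Output $L':=\{b\}\times S$ and the allowances $s'_i$ of this type. For
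$b\leq K^7$, the new palette is $Q'_b:=\{b\}\times\bigcup_{k\leq 2b}Q_k$. Its size
is at most $B\Delta(2b)^\eta H\leq B'b^\eta\Delta$. By~\eqref{eq:allow}, we have
defined an $(\alpha/4,B')$-scheme of radius $t-1$.

To bound its error, let $\xi_i$ be the probability, given $W_i$, that the old
scheme violates $vv_i$. Thus $\sum_i\E\xi_i\leq\eps$. For every scale $k$ and
both modes,
\begin{equation}\label{eq:edge}
\sum_{c\in Q_k}a_{c,i}(v)\,a_{c,i}(v_i)\leq
\sigma_i(v)+\sigma_i(v_i)+k\Gamma^2\xi_i.
\end{equation}
Indeed, fix $W_i$ and draw $Y_{-i}(v)$ and $Y_{-i}(v_i)$ independently from the
tilted distributions of the two nodes. The left side of~\eqref{eq:edge} is the
expectation of
\[
\varphi(v)\varphi(v_i)\,J_i(v)J_i(v_i)\,|L(v)\cap L(v_i)|.
\]
If the edge is not violated, this is at most $J_i(v)s_i(v)+J_i(v_i)s_i(v_i)$. If
it is violated, this is at most $k\varphi(v)\varphi(v_i)$. By~\eqref{eq:damp} and
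(T2), the latter outcomes contribute at most $k\Gamma^2\xi_i$.

\medskip\noindent\emph{Step 5: Violated edges.}
Suppose that the new lists of $v$ and $v_i$ share $m\geq 1$ elements. Then both
nodes chose the same type. Each shared color $c$ has $w_c\geq\theta$ at both
nodes. If $a_{c,i}<\theta/4$ at one of them, then $c$ contributes at least $1$ to
the first term of $\kappa_i$ there. Otherwise, $c$ contributes at least
$\theta^2/16$ to the left side of~\eqref{eq:edge}. As
$16k/\theta^2\leq 16A^2b^3\leq K^{22}/3$, it follows that
\[
m\leq\kappa_i(v)+\kappa_i(v_i)+\tfrac13K^{22}\Gamma^2\xi_i.
\]
If $K^{22}\Gamma^2\xi_i\leq 1$, one endpoint has $\kappa_i\geq(m-1/3)/2\geq m/3$,
and hence $\hat\kappa_i\geq m$. The new scheme therefore violates $vv_i$ only if
$K^{22}\Gamma^2\xi_i>1$, or if $\hat\kappa_i>s'_i$ for the chosen type at one of
the endpoints. By Markov's inequality, \eqref{eq:allow}, and (T3), the expected
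number of violated edges at $v$ is at most
\begin{equation}\label{eq:violations}
K^{22}\Gamma^2\eps+2\cdot\frac1{2K}\leq\frac2K.
\end{equation}

\medskip\noindent\emph{Step 6: Empty lists.}
Call $c\in Q_k$ \emph{light} at $X$ if $k>K$ or $w_c\leq K^{-6}$. Define the
following functions of $X$:
\[
M_k:=\frac1k\sum_{c\in Q_k\mbox{\scriptsize\ light}}w_c\leq 1,\qquad
M:=\sum_kM_k.
\]
We first bound $m_k:=\E M_k$. For each $c\in Q_k$, apply
Lemma~\ref{lemma:density}(ii) to
$f=\varphi\,\one[c\in L]\,\one[c\mbox{ is light}]$ and $f_i=fJ_i$. The conditional
expectations of the $f_i$ are at most $a_{c,i}$. The means $\mu_c$ sum to $km_k$,
so $\Delta\sum_c\mu_c^2\geq k^{2-\eta}m_k^2/B$ by the Cauchy--Schwarz inequality.
We sum the bounds of the lemma over $c$ and compare with~\eqref{eq:edge}.

For $k>K$ we use the lenient mode and the bound $\E_\pi f\leq 1$. Since
$P_i\leq 2\pi_i$, we have $\sum_i\E\sigma_i\leq 2Bk^{2-\alpha}$. Therefore
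\[
\frac{k^{2-\eta}m_k^2}{Bg_t}\leq km_k+4Bk^{2-\alpha}+k\Gamma^2\eps
\leq 6Bk^{2-\alpha}.
\]
For $k\leq K$ we use the strict mode and the bound $\E_\pi f\leq K^{-6}$. This
gives
\[
\frac{k^{2-\eta}m_k^2}{Bg_t}\leq(BK^2+1)K^{-3}km_k+k\Gamma^2\eps
\leq\frac{3Bk}{K}.
\]
As $3\eta\leq\alpha/2$, in both cases
$m_k^2\leq 6B^2g_t\,k^{-2\eta}K^{-\alpha/2}$. Summing over $k$,
\begin{equation}\label{eq:light}
\E M\leq 3BHg_t\,K^{-\alpha/4}.
\end{equation}

Now suppose that no type is available at $X$. For $k\leq K$, rank the colors of
$Q_k$ by decreasing $w_c$, starting at rank $1$, and consider their contributions
to $p_k=\sum_cw_c/k$.
\begin{itemize}
\item The ranks below $k/2$ contribute at most $p_k/2$, since $w_c\leq p_k$.
\item For each type $(k,b)$, the ranks in $[b,2b)$ have $w_c<\theta$. They
contribute at most $b\theta/k=b^{-2\eta}/A\leq 2(kb)^{-\eta}/A$.
\item All other ranks exceed $K^7$. These colors have $w_c\leq k/K^7\leq K^{-6}$
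and are light.
\end{itemize}
For $k>K$ we have $p_k=M_k$. Altogether,
$\sum_kp_k\leq\frac12\sum_kp_k+\frac18+M$. Hence $M\geq 1/8$ or
$\sum_kp_k<1/2$.

By~\eqref{eq:light}, the former has probability at most
$24BHg_tK^{-\alpha/4}$. By~\eqref{eq:damp},
$\sum_kp_k\geq 3/4-\Gamma\Pr[L=\emptyset\,|\,X]$, so the latter has probability
at most $4\Gamma\eps\leq 1/K$. Together with~\eqref{eq:violations}, the error of
the new scheme is at most
\[
24BHg_tK^{-\alpha/4}+3/K\leq 30BHg_tK^{-\alpha/4}\leq K^{-\alpha/8}.\qedhere
\]
\end{proof}

At radius zero, adjacent nodes act independently, and a direct calculation
suffices.

\begin{lemma}\label{lemma:base}
If $\alpha\geq 24\eta$ and $\Delta\geq(8BH)^{9/\alpha}$, every
$(\alpha,B)$-scheme of radius $0$ has error larger than $1/(16BH^2)$.
\end{lemma}
\begin{proof}
Suppose that the error is $\eps\leq 1/(16BH^2)$, and let $p_k:=\Pr[|L|=k]$. We
show that $p_k\leq k^{-\eta}/(2H)$ for all $k$. The list is then empty with
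probability at least $1/2$, a contradiction.

First let $Bk^2\leq\Delta/2$, and set $a_{c,i}:=\Pr[c\in L,\ s_i=0]$ for
$c\in Q_k$. A list of size $k$ comes with at least $\Delta/2$ zero allowances, so
$\sum_{c,i}a_{c,i}\geq kp_k\Delta/2$. A common color on an edge with two zero
allowances is a violation. By the Cauchy--Schwarz inequality,
\[
k\eps\geq\sum_{c,i}a_{c,i}^2\geq\frac{(kp_k\Delta/2)^2}{Bk^\eta\Delta^2}.
\]
Hence $p_k^2\leq 4B\eps k^{\eta-1}\leq k^{-2\eta}/(4H^2)$.

Otherwise $k^2>\Delta/(2B)\geq(8BH)^{8/\alpha}$. Counting the common colors from
$Q_k$ on all edges at $v$ gives
\[
\frac{k^{2-\eta}p_k^2}{B}\leq\Delta\sum_{c\in Q_k}\Pr[c\in L]^2
\leq 2Bk^{2-\alpha}+k\eps\leq 3Bk^{2-\alpha}.
\]
Hence $p_k^2\leq 3B^2k^{-2\eta}k^{-\alpha/2}\leq k^{-2\eta}/(4H^2)$.
\end{proof}

Combining the last two lemmas yields a tower with one level per round.

\begin{theorem}\label{thm:local}
There is an absolute constant $c_0\geq 1$ such that the following holds for all
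$r\geq 1$, $C\geq 1$, and $\Delta\geq(2C)^{c_05^r}$. Every coloring rule of radius
$r$ with at most $C\Delta$ colors has error larger than
\[
1\big/\tow_r\!\big((2C\log^*\Delta)^{c_05^r}\big).
\]
\end{theorem}
\begin{proof}
Choose $\eta:=4^{-r}/24$, so that $H\leq 48\cdot 4^r$. For $0\leq t\leq r$, set
$\alpha_t:=4^{t-r}\geq 24\eta$ and $B_t:=H^{10(r-t)}C$. With $p:=304\cdot 4^r$,
define
\[
Z_0:=30B_0H^2g_r,\qquad Z_t:=2^{Z_{t-1}^p}.
\]
We claim that every $(\alpha_t,B_t)$-scheme of radius $t$ has error larger than
$1/Z_t$.

Since $8B_0H\leq(2C)^{\BO(r^2)}$ and $r^24^r\in\BO(5^r)$, a sufficiently large
$c_0$ ensures that $\Delta\geq(8B_0H)^{9/\alpha_0}$. The claim for $t=0$ thus
follows from Lemma~\ref{lemma:base}. Suppose that it holds for $t-1$, but some
scheme of radius $t$ has error at most $1/Z_t$. Set $K:=Z_{t-1}^{8\cdot 4^r}$.
Then $K\geq Z_0^{8/\alpha_t}\geq(30B_tHg_t)^{8/\alpha_t}$ and $Z_t=2^{K^{38}}$.
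Lemma~\ref{lemma:eliminate} provides an $(\alpha_{t-1},B_{t-1})$-scheme of radius
$t-1$ with error at most $K^{-\alpha_t/8}\leq 1/Z_{t-1}$, a contradiction.

For $t=r$, the claim bounds the error of a coloring rule from below by $1/Z_r$.
As $Z_{t-1}^p\geq 2p$, we have $Z_t^{2p}\leq 2^{Z_{t-1}^{2p}}$, and therefore
$Z_r\leq\tow_r(Z_0^{2p})$. Finally, $Z_0\leq(2C\log^*\Delta)^{\BO(r^2)}$, so
$Z_0^{2p}\leq(2C\log^*\Delta)^{c_05^r}$ if $c_0$ is sufficiently large.
\end{proof}

It remains to pass from algorithms on finite trees to coloring rules.

\begin{lemma}\label{lemma:transfer}
Let $\Delta\geq 2$ and $n\geq 2\Delta^{r+2}$. Suppose that an $r$-round algorithm
$q$-colors every $n$-node tree of maximum degree $\Delta$ with probability at
least $1/2$. Then there is a coloring rule of radius $r$ with $q$ colors and
error at most $8\Delta^{r+2}/n$.
\end{lemma}
\begin{proof}
The nodes of the infinite tree within distance $r+1$ of $v$ or $v_i$ form a
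subtree with at most $2\Delta^{r+1}$ nodes. Call $vv_i$ its central edge. For each
port $i$, take $N:=\lfloor n/(2\Delta^{r+2})\rfloor$ copies of this subtree. Chain
all copies by edges between distinct leaves, and attach a path to a further leaf
to obtain a tree on $n$ nodes. The endpoints of the central edges do not notice
these additions within $r$ rounds.

Label each node with a uniform identifier from $[n^3]$ and its random bits, all
independently. On $r$-views of the infinite tree, the algorithm defines a map to
$[q]$. We extend it arbitrarily to views with repeated identifiers or without a
valid output. The identifiers in the finite tree are distinct with probability at
least $3/4$. Thus, with probability at least $3/8$, no central edge is
monochromatic.

Being measurable, the map agrees with one that reads only finitely many bits per
node, except with probability $1/(8n)$. This is a coloring rule, and under it no
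central edge is monochromatic with probability at least $1/4$. If its error is
$\eps$, the independence of the copies bounds this probability by $e^{-N\eps}$.
Hence $\eps\leq 2/N\leq 8\Delta^{r+2}/n$.
\end{proof}

\begin{theorem}\label{thm:lower}
Let $\Delta\geq\log n$ and $C\geq 1$. Any algorithm that colors every $n$-node
tree of maximum degree $\Delta$ with at most $C\Delta$ colors, with probability
at least $1/2$, needs at least
\[
\min\{\log^* n-\log^*(C+\log^* n),\ \log_\Delta n\}-\BO(1)
\]
rounds. The additive constant is absolute.
\end{theorem}
\begin{proof}
Suppose that $r\geq 1$ rounds suffice, and that $r$ is smaller than the minimum
by at least a large constant $c_1\geq 4$. Set $M:=C+\log^* n$ and
$Z:=(2C\log^*\Delta)^{c_05^r}$. Since $r$, $C$, and $\log^*\Delta$ are at most
$M$, we have $\log^* Z\leq\log^* M+\BO(1)$. For large $c_1$, it follows that
\[
\log^*\tow_r(Z)=r+\log^* Z<\log^* n-1\leq\log^*\Delta.
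\]
Thus $\Delta>\tow_r(Z)\geq Z\geq 8$, and Theorem~\ref{thm:local} shows that every
rule of radius $r$ has error larger than $1/\Delta$. On the other hand,
$n\geq\Delta^{r+4}$, so Lemma~\ref{lemma:transfer} yields a rule of error at most
$8/\Delta^2\leq 1/\Delta$.
\end{proof}

\subsection{Consequences}

For $\Delta\leq n^{1/\log^* n}$, the minimum in Theorem~\ref{thm:lower} is
attained by its first term, which matches Theorem~\ref{thm:upper}.

\begin{corollary}\label{coro:tight}
Let $\delta>0$ be a constant, $1+\delta\leq C\leq\log n$, and
$\log^2 n\leq\Delta\leq n^{1/\log^* n}$. The randomized complexity of
$C\Delta$-coloring is $\log^* n-\log^*(C+\log^* n)\pm\BO(1)$. For constant $C$,
it is $\log^* n-\log^*\log^* n\pm\BO(1)$.
\end{corollary}

The lower bound also applies to smaller palettes. We combine it with
Lemma~\ref{lemma:trees} and with the algorithm of~\cite[Theorem~1]{HNT}, which
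computes a $(\Delta+1)$-coloring in $\BO(\log^* n)$ rounds w.h.p.\ if
$\Delta\geq\log^{2+\delta}n$.

\begin{corollary}
For constant $\delta>0$ and $\log^{2+\delta}n\leq\Delta\leq n^{1/\log^* n}$, the
randomized complexity of $(\Delta+1)$-coloring is $\Theta(\log^* n)$. On trees,
for all $\Delta\geq\log^3 n$, it is $\Theta(\min\{\log^* n,\log_\Delta n\})$ up
to an additive constant.
\end{corollary}

Since trees are $2$-colorable, they are valid inputs for the algorithms
of~\cite{FHM,FHJM}, which use at most $\Delta$ colors. Their running time of
$\BO(\log^* n)$ for high degrees is therefore also optimal whenever
$\Delta\leq n^{1/\log^* n}$.

Finally, we determine what a fixed number of rounds can achieve.

\begin{corollary}\label{coro:tradeoff}
Fix $r\geq 1$ and let $\log^2 n\leq\Delta\leq n^{1/(r+3)}$. The smallest number
of colors that a randomized algorithm can attain in $r$ rounds is
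$\Delta\cdot(\log^{(r)}n)^{\Theta(1)}$, where the constants in the exponent may
depend on $r$.
\end{corollary}
\begin{proof}
The upper bound is Corollary~\ref{coro:constant}. Conversely, suppose that
$C\Delta$ colors suffice, where $C\geq 1$. If $\Delta<(2C)^{c_05^r}$, then
$C\geq(\log n)^{\Omega(1)}$ and we are done. Otherwise, Theorem~\ref{thm:local}
and Lemma~\ref{lemma:transfer} give
\[
(2C\log^*\Delta)^{c_05^r}\geq\log^{(r)}\big(n^{1/(r+3)}/8\big)
\in\Omega(\log^{(r)}n).
\]
As $\log^*\Delta\leq(\log^{(r)}n)^{o(1)}$, the claim follows.
\end{proof}

\end{document}
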